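\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{center}
{\Large\bf Prescribed Picard rank jumps over number fields\\ and the $S$-integrality question for special divisors}
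\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.}
Let $x$ be a point of a GSpin Shimura variety of dimension $b\geq 3$ over a number field. Assume that $x$ has good reduction everywhere and lies on no special divisor. Jiang asked whether only finitely many special divisors $\cZ(m)$ are $S$-integral to such a point. We prove that the number of such $m$ in any interval $[M,e^M]$ is bounded, so that there are $O(\log^*X)$ of them up to $X$. We deduce finiteness for points that come from a smaller GSpin Shimura variety. As applications, a generic abelian surface with potentially good reduction acquires multiplication by $\bZ[t]/(t^2-m)$ modulo some prime outside $S$ for all but $O(\log^*X)$ integers $m\leq X$, and there is a similar statement for K3 surfaces. The new ingredient is a gap principle for complex and $p$-adic periods of K3 type.

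\medskip
\noindent\textit{2020 Mathematics Subject Classification}: 11G18, 14G40, 11G10, 14J28.

\tableofcontents

\section{Introduction}

Let $(L,Q)$ be a maximal quadratic lattice of signature $(b,2)$ with $b\geq3$. Let $\cM$ be the integral model over $\bZ$ of the associated GSpin Shimura variety, and let $\cZ(m)$, $m\geq1$, be its special divisors. Let $K$ be a number field and let $x\in\cM(\cO_K)$ be a point whose generic fiber lies on no $\cZ(m)$. We write $l_\fp(m)$ for the intersection multiplicity of $x$ and $\cZ(m)$ at a prime $\fp$. Given a finite set $S$ of places of $K$ containing the archimedean ones, we say that $\cZ(m)$ is \emph{$S$-integral to $x$} if $l_\fp(m)=0$ for all $\fp\notin S$.

Call a set $\Delta$ of positive integers \emph{tower-sparse} if
\[
\sup_{M\geq1}\ \#\bigl(\Delta\cap[M,e^M]\bigr)<\infty .
\]
Such a set has $O(\log^*X)$ elements up to $X$, where $\log^*X$ is the number of times the logarithm must be applied to $X$ to reach a value at most $1$. The factorials and the numbers $2^{2^n}$, for example, are too dense to be tower-sparse. Our main result is the following.

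\begin{theorem}\label{T:main}
The set of $m$ for which $\cZ(m)$ is $S$-integral to $x$ is tower-sparse. More precisely, there is a constant $c>0$, independent of $S$, such that
\[
\sum_{\fp\notin S}l_\fp(m)\log N\fp\ \geq\ c\,m^{b/2}\log m
\]
for all $m$ outside a tower-sparse set.
\end{theorem}

The theorem bears on two circles of questions, which we discuss in turn.

\subsection{Real multiplication and Picard lattices of reductions}
Chai and Oort \cite{CO06} over function fields, and Charles \cite{Cha18} over number fields, used intersections with modular curves to find infinitely many places where two elliptic curves become isogenous. Shankar and Tang \cite{ST20} treated abelian surfaces with real multiplication. Shankar, Shankar, Tang and Tayou \cite{SSTT} then proved that a point $x$ as above meets $\bigcup_m\cZ(m)$ at infinitely many primes, and Tayou \cite{Tay} removed the hypothesis of good reduction. See \cite{MT} for a variant concerning Brauer classes.

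In \cite{SSTT} the contribution of a fixed prime is bounded on average over $m$. This produces exceptional primes, but it does not allow $m$ to be chosen from a very thin set. Over function fields more is known. For generically almost ordinary abelian surfaces without real multiplication, Jiang \cite{Jia} showed that $m$ can be chosen from any infinite set of nonzero squares modulo $p$. Theorem~\ref{T:main} gives a number field counterpart for every set that is not tower-sparse.

\begin{theorem}\label{T:appl}
Let $\Delta$ be a set of positive integers which is not tower-sparse.
\begin{enumerate}
\item Let $A/K$ be a principally polarized abelian surface with $\End(A_{\overline K})=\bZ$ and with potentially good reduction everywhere. There are infinitely many primes $\fp$ such that $\End(A_{\overline{\mathbb F}_\fp})$ contains $\bZ[t]/(t^2-m)$ for some $m\in\Delta$.
\item Let $Y/K$ be a K3 surface with potentially good reduction everywhere. Suppose that $\Pic(Y_{\overline K})=\bZ\xi$, where $\xi^2=2d$ and $d$ is squarefree. There are infinitely many primes $\fp$ such that $Y_{\overline{\mathbb F}_\fp}$ carries a line bundle orthogonal to $\xi$ of self-intersection $-2m$ for some $m\in\Delta$.
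\end{enumerate}
In both cases, given $S$, every $m$ outside a tower-sparse set occurs at some prime $\fp\notin S$.
\end{theorem}

\subsection{The $S$-integrality question}
Baker, Ih and Rumely \cite{BIR} proved that only finitely many torsion points of an elliptic curve are $S$-integral to a given non-torsion point. There are analogues for singular moduli in \cite{Hab,HMR}. For Shimura varieties of any dimension, Jiang raised the following question.

\begin{question}[{\cite[\S1.2]{Jia}}]\label{Q}
Are only finitely many special divisors $S$-integral to a given non-CM point?
\end{question}

Its analogue over global function fields is treated in \cite{Jia} for almost ordinary abelian surfaces, and by Jiang and Shankar \cite{JS} for ordinary families of K3 type.

Theorem~\ref{T:main} falls short of a full answer. It does not exclude an infinite sequence of exceptions growing like a tower of exponentials, and we treat neither bad reduction nor $b\leq2$. We obtain finiteness in the two situations below. The second uses the lattices $\Lambda_v$ and the functions $u_v$ introduced in \S\ref{sub:gapintro}.

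\begin{theorem}\label{T:finite}
Let $x$ be as in Theorem~\ref{T:main}.
\begin{enumerate}
\item Suppose that $L$ is a direct summand, as a $\bZ$-module, of a maximal lattice $L^\sharp$ of signature $(b^\sharp,2)$ with $b^\sharp>b$. Only finitely many of the special divisors $\cZ^\sharp(m)$ attached to $L^\sharp$ are $S$-integral to the image of $x$.
\item Suppose that $u_v(\lambda)\leq o(|\lambda|^b\log|\lambda|)$ as $|\lambda|\to\infty$ in $\Lambda_v$, for every $v\in S$. Then only finitely many $\cZ(m)$ are $S$-integral to $x$.
\end{enumerate}
\end{theorem}

\subsection{Outline of the proof}
We start from the height computation of \cite{SSTT}. It writes a quantity of size $m^{b/2}\log m$ as a sum of nonnegative local terms $t_v(m)$, one for each place $v$. If $\cZ(m)$ is $S$-integral to $x$, then some $v\in S$ carries a positive proportion of this sum.

The term $t_v(m)$ is a weighted count of the vectors of norm $m$ in a lattice. The weight of a vector measures how close it is to being a special endomorphism of $x$. We prove two statements.
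\begin{enumerate}
\item If $t_v(m)$ is a positive proportion of the total, then a \emph{single} vector already carries a positive proportion of the total (Proposition~\ref{P:single}).
\item Only boundedly many vectors with this property have length in $[M,e^M]$ (Theorem~\ref{T:gap}).
\end{enumerate}
Both rest on the fact that the global formula bounds the weight of every individual vector. This Diophantine bound, and the idea of applying it to short vectors of auxiliary lattices, are due to \cite{SSTT}. What we add are (1) and (2), which replace the average over $m$ and treat all places in the same way.

\subsection{A gap principle for periods}\label{sub:gapintro}
For each place $v$ we define in \S\ref{sec:prelim} a lattice $\Lambda_v$ with a Euclidean norm $|\cdot|$, and an injective period homomorphism $\per_v$ from $\Lambda_v$ to a normed space. At an archimedean place, $\Lambda_v$ is the Betti lattice and $\per_v$ measures the failure of a class to have type $(0,0)$. At a finite place, $\Lambda_v$ is a lattice of special endomorphisms of the reduction and $\per_v$ is the obstruction to lifting. Put
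\[
u_v(\lambda)=-\log\|\per_v(\lambda)\|,\qquad H(r)=r^b\log(2+r).
\]
The Diophantine bound says that $u_v(\lambda)\leq C H(|\lambda|)$ for $\lambda\neq0$. For $\eta>0$, we call a nonzero $\lambda\in\Lambda_v$ \emph{$\eta$-extremal} if $u_v(\lambda)\geq\eta H(|\lambda|)$.

\begin{theorem}\label{T:gap}
For every place $v$ and every $\eta>0$, the number of $\eta$-extremal vectors $\lambda\in\Lambda_v$ with $M\leq|\lambda|\leq e^M$ is bounded independently of $M\geq1$.
\end{theorem}

The proof is in the spirit of the classical gap principles of Diophantine approximation. A linear relation among extremal vectors of very different lengths would make the period of the shortest one smaller than the Diophantine bound allows.

\subsection{Organization of the paper}
In \S\ref{sec:prelim} we recall special divisors and define the period maps. In \S\ref{sec:AIT} we state the input from arithmetic intersection theory. We prove Theorem~\ref{T:gap} in \S\ref{sec:gap}, estimate the local terms in \S\ref{sec:local}, and prove the remaining theorems in \S\ref{sec:proofs}.

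\subsection{Notation}
From now on a \emph{place} $v$ is either an embedding $\sigma:K\to\bC$ or a prime $\fp$ of $K$, and $S$ contains all the embeddings. We put
\[
T(m)=m^{b/2}\log(2m),\qquad e(y)=e^{2\pi iy},\qquad u_v(0)=+\infty .
\]
Constants, including those implied by $\ll$ and $O(\cdot)$, may depend on $L$, $K$, $x$ and the place under consideration. They do not depend on the parameters $m$, $t$, $\delta$, $\eta$ unless we say so. Note that $H$ is increasing and that $H(Br)\geq B^bH(r)$ for $B\geq1$.

\section{Preliminaries}\label{sec:prelim}

\subsection{GSpin Shimura varieties and special divisors}\label{sub:gspin}
We follow \cite[\S4]{AGHMP}; see also \cite{MP16} and \cite[\S2]{SSTT}. The form $Q$ is $\bZ$-valued on $L$, and \emph{maximal} means that it is $\bZ$-valued on no larger lattice in $L_\bQ$. The model $\cM$ is a flat normal Deligne--Mumford stack over $\bZ$ which carries a Kuga--Satake abelian scheme. A point of $\cM$ over a finite extension of $\bQ_p$ extends to the ring of integers if its Kuga--Satake variety has potentially good reduction.

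To a connected $\cM$-scheme $U$ is attached a positive definite lattice $(V(U),Q)$ of rank at most $b+2$, the lattice of \emph{special endomorphisms}. Its elements satisfy $\lambda\circ\lambda=[Q(\lambda)]$. The special divisor $\cZ(m)\to\cM$ represents the functor
\[
U\longmapsto\{\lambda\in V(U):Q(\lambda)=m\}.
\]
It determines an effective Cartier divisor on $\cM$, and $l_\fp(m)$ is the multiplicity at $\fp$ of the pullback of this divisor along $x$.

We need two further facts from \cite[\S\S4.3--4.5]{AGHMP}.
\begin{enumerate}
\item[(a)] Over $\bZ_{(p)}$, the lattice $V(U)$ is a subgroup of $\End(\cA_U)$. Here $\cA$ is the pullback of the Kuga--Satake scheme of a lattice which contains $L$ and is self-dual at $p$. An endomorphism of $\cA_U$ belongs to $V(U)$ as soon as its fiber at one geometric point is special.
\item[(b)] Let $L\subset L^\sharp$ be as in Theorem~\ref{T:finite}(1), and let $L^\perp$ be the orthogonal complement of $L$ in $L^\sharp$. After inverting finitely many primes, there is a morphism $\cM\to\cM^\sharp$ and there are isometric embeddings $V(U)\oplus L^\perp\to V^\sharp(U)$.
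\end{enumerate}

\subsection{Periods at an archimedean place}
Let $\sigma:K\to\bC$. The point $x^\sigma$ is represented by a lattice $\Lambda_\sigma$ in the genus of $L$ together with an oriented negative definite plane $P_\sigma\subset\Lambda_\sigma\otimes\bR$. Give $P_\sigma$ the norm $\|y\|=\sqrt{-Q(y)}$, and let
\[
\per_\sigma:\Lambda_\sigma\otimes\bR\longrightarrow P_\sigma
\]
be the orthogonal projection. Then
\begin{equation}\label{eq:majorant}
|\lambda|^2=Q(\lambda)+2\|\per_\sigma(\lambda)\|^2
\end{equation}
defines a Euclidean norm on $\Lambda_\sigma\otimes\bR$. A nonzero $\lambda\in\Lambda_\sigma$ with $\per_\sigma(\lambda)=0$ would place $x^\sigma$ on $\cZ(Q(\lambda))$. Hence $\per_\sigma$ is injective on $\Lambda_\sigma$. We define
\begin{equation}\label{eq:tsigma}
t_\sigma(m)=2\sum_{\substack{\lambda\in\Lambda_\sigma,\ Q(\lambda)=m\\ \|\per_\sigma(\lambda)\|^2\leq m}}\log\frac{m}{\|\per_\sigma(\lambda)\|^2}.
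\end{equation}
This is a finite sum of nonnegative terms.

\subsection{Periods at a finite place}
Let $\fp$ lie over $p$, and let $R$ be the completed maximal unramified extension of $\cO_{K_\fp}$. For $n\geq1$ put $\Lambda_{\fp,n}=V(\operatorname{Spec}R/\fp^n)$, where $\operatorname{Spec}R/\fp^n$ maps to $\cM$ through $x$. By rigidity these lattices form a decreasing chain. By \S\ref{sub:gspin}(a), the lattice $\Lambda_{\fp,n}$ consists of the elements of $\Lambda_{\fp,1}$ which lift to endomorphisms of $\cA_{R/\fp^n}$. We use the norm $|\lambda|=\sqrt{Q(\lambda)}$ on all of them.

The moduli interpretation of $\cZ(m)$ gives
\begin{equation}\label{eq:lp}
l_\fp(m)=\sum_{n\geq1}\#\{\lambda\in\Lambda_{\fp,n}:Q(\lambda)=m\};
\end{equation}
see \cite[\S7]{SSTT}. The left side is finite, because the generic fiber of $x$ is not on $\cZ(m)$. Therefore $\bigcap_n\Lambda_{\fp,n}=0$. For $\lambda\neq0$, let $n(\lambda)$ be the largest $n$ with $\lambda\in\Lambda_{\fp,n}$. We define
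\begin{equation}\label{eq:tp}
t_\fp(m)=l_\fp(m)\log N\fp=\sum_{\lambda\in\Lambda_{\fp,1},\ Q(\lambda)=m}n(\lambda)\log N\fp .
\end{equation}

As in \cite[\S4]{ST20}, deformation theory linearizes the function $n(\lambda)$. Define $n_0$ by $\fp^{n_0}R=p^2R$, and put $\Lambda_\fp=\Lambda_{\fp,n_0}$. For every $n\geq n_0$, the ideal generated by $p^2$ in $R/\fp^n$ has nilpotent divided powers. Let $D=H^1_{\rm dR}(\cA_R/R)$, with Hodge filtration $\Fil\subset D$. By Grothendieck--Messing theory \cite{Mes}, each $\lambda\in\Lambda_\fp$ induces an $R$-linear endomorphism of $D$ which depends additively on $\lambda$. Moreover, $\lambda$ lifts to $R/\fp^n$ if and only if this endomorphism preserves $\Fil$ modulo $\fp^n$.

Let $\per_\fp(\lambda)\in\Hom_R(\Fil,D/\Fil)$ be the induced map. Give this free $R$-module the norm $\|\phi\|=(N\fp)^{-n}$, where $\fp^n$ is the exact power of $\fp$ dividing $\phi$. Then $\per_\fp$ is an injective homomorphism, and
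\begin{equation}\label{eq:un}
u_\fp(\lambda)=n(\lambda)\log N\fp\qquad(0\neq\lambda\in\Lambda_\fp).
\end{equation}

At every place $v$ the norm $\|\cdot\|$ satisfies the triangle inequality, and
\begin{equation}\label{eq:scaling}
|a|^{-[K:\bQ]}\,\|\per_v(\lambda)\|\leq\|\per_v(a\lambda)\|\leq|a|\,\|\per_v(\lambda)\|\qquad(0\neq a\in\bZ).
\end{equation}

\section{Arithmetic intersection theory}\label{sec:AIT}

\subsection{Global intersections}
Let $\Phi_m$ be Bruinier's Green function for $\cZ(m)$ \cite{Bru}. We use the following result from \cite[\S\S3 and 5]{SSTT}; see also \cite[\S5]{MT}. Part (1) rests on the modularity theorem of Howard and Madapusi Pera \cite{HMP}.

\begin{theorem}[Shankar--Shankar--Tang--Tayou]\label{T:SSTT}
Let $m\to\infty$ through the integers represented by $L$.
\begin{enumerate}
\item The height of $x$ with respect to $(\cZ(m),\Phi_m)$ satisfies
\[
c_0\sum_\sigma\Phi_m(x^\sigma)+\sum_\fp l_\fp(m)\log N\fp=O(m^{b/2}),
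\]
where $c_0>0$ is a constant fixed by the normalization of Green functions.
\item For each $\sigma$ we have
\[
\Phi_m(x^\sigma)=c(m)\log m+t_\sigma(m)+o(m^{b/2}\log m).
\]
Here $c(m)$ is a Fourier coefficient of the Eisenstein series of weight $1+b/2$ attached to $L$, and $-c(m)\asymp m^{b/2}$.
\end{enumerate}
\end{theorem}

Our $t_\sigma(m)$ is the quantity written $A(m,\mathcal Y^\sigma)$ in \cite{SSTT}. The condition on $m$ is vacuous. Indeed, each $L\otimes\bZ_\ell$ is maximal of rank at least $5$, so it contains a hyperbolic plane. An indefinite lattice of rank at least $4$ represents every nonzero integer that it represents locally.

\begin{corollary}\label{C:global}
There are constants $c_1,c_2>0$ such that
\begin{align}
\sum_v t_v(m)&\geq c_1T(m)\quad\text{for all large }m,\label{eq:lower}\\
\sum_v t_v(m)&\leq c_2T(m)\quad\text{for all }m\geq1.\label{eq:upper}
\end{align}
\end{corollary}

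\begin{proof}
Substituting (2) into (1) gives
\[
c_0\sum_\sigma t_\sigma(m)+\sum_\fp t_\fp(m)=c_0[K:\bQ]\,|c(m)|\log m+o(T(m)).
\]
All the $t_v(m)$ are nonnegative, and their sum is finite for each $m$. Both bounds follow.
\end{proof}

\subsection{The Diophantine bound}
The next statement is the bound of \cite{SSTT}, in the form in which we shall use it.

\begin{lemma}\label{L:Liouville}
For each place $v$ there is a constant $C_1\geq1$ such that $u_v(\lambda)\leq C_1H(|\lambda|)$ for all nonzero $\lambda\in\Lambda_v$.
\end{lemma}

\begin{proof}
Put $m=Q(\lambda)$. If $v=\fp$, then $m=|\lambda|^2\geq1$, and $u_\fp(\lambda)\leq t_\fp(m)$ by \eqref{eq:tp} and \eqref{eq:un}.

If $v=\sigma$, we may assume that $u_\sigma(\lambda)>0$. Discarding finitely many vectors, we may also assume that $|\lambda|^2\geq3$. Then \eqref{eq:majorant} gives $1\leq m\leq|\lambda|^2$. So $\lambda$ occurs in \eqref{eq:tsigma}, and $u_\sigma(\lambda)\leq t_\sigma(m)$.

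In both cases \eqref{eq:upper} gives $u_v(\lambda)\leq c_2T(m)\ll H(|\lambda|)$.
\end{proof}

\section{The gap principle}\label{sec:gap}

Fix a place $v$, and write $\Lambda$, $\per$, $u$ for $\Lambda_v$, $\per_v$, $u_v$. We may assume that $\Lambda\neq0$.

\subsection{Periods in a linear span}
Small periods remain small under linear combinations, up to a logarithmic loss.

\begin{lemma}\label{L:span}
There is a constant $C_2\geq1$ with the following property. Let $X\geq2$, and let $\mu,\lambda_1,\dots,\lambda_k\in\Lambda$ have length at most $X$. If $\mu$ lies in the $\bQ$-span of the $\lambda_i$, then
\[
u(\mu)\geq\min_i u(\lambda_i)-C_2\log X .
\]
\end{lemma}

\begin{proof}
We may assume that the $\lambda_i$ are linearly independent, so that $k\leq b+2$. In a fixed basis of $\Lambda$, all the vectors have coordinates $O(X)$. Cramer's rule gives a relation $a\mu=\sum_i a_i\lambda_i$ with integers $a\neq0$ and $a_i$ of size $O(X^{b+2})$. By \eqref{eq:scaling},
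\[
\|\per(\mu)\|\leq|a|^{[K:\bQ]}\sum_i|a_i|\,\|\per(\lambda_i)\| .
\]
Take logarithms.
\end{proof}

\subsection{Proof of Theorem~\ref{T:gap}}
Choose $B>1$ with $B^b>2C_1/\eta$. For bounded $M$, all the vectors in question lie in a fixed finite set. Since $b\geq3$, we may therefore assume that
\begin{equation}\label{eq:Mlarge}
\tfrac12\eta H(M)\geq C_2M\geq\log2 .
\end{equation}
Let $\mathcal E$ be the finite set of $\eta$-extremal vectors with length in $[M,e^M]$.

\smallskip
\emph{Step 1: vectors of comparable length.} Let $r\geq M$, and let $\lambda\neq\lambda'$ be elements of $\mathcal E$ with lengths in $[r,Br)$. By the triangle inequality and \eqref{eq:Mlarge},
\[
u(\lambda-\lambda')\geq\eta H(r)-\log2\geq\tfrac12\eta H(r).
\]
If $|\lambda-\lambda'|\leq r/B$, then Lemma~\ref{L:Liouville} gives
\[
u(\lambda-\lambda')\leq C_1B^{-b}H(r)<\tfrac12\eta H(r),
\]
a contradiction. So these vectors lie in a ball of radius $Br$ and are more than $r/B$ apart. Comparing volumes, there are at most $(2B^2+1)^{b+2}$ of them.

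\smallskip
\emph{Step 2: vectors of very different length.} Suppose that $\mathcal E$ is nonempty, and let $\lambda_1$ be a shortest element. Given $\lambda_i$, let $\lambda_{i+1}$ be a shortest element of $\mathcal E$ of length at least $B|\lambda_i|$, if there is one. We obtain $\lambda_1,\dots,\lambda_k$, and every element of $\mathcal E$ has its length in one of the intervals $[\,|\lambda_i|,B|\lambda_i|\,)$.

We claim that $\lambda_1,\dots,\lambda_k$ are linearly independent. Otherwise some $\lambda_j$ with $j<k$ lies in the $\bQ$-span of $\lambda_{j+1},\dots,\lambda_k$. For $i>j$ we have
\[
u(\lambda_i)\geq\eta H(B|\lambda_j|)\geq\eta B^bH(|\lambda_j|).
\]
Lemma~\ref{L:span} with $X=e^M$, together with \eqref{eq:Mlarge}, now gives
\[
u(\lambda_j)\geq\eta B^bH(|\lambda_j|)-C_2M\geq\tfrac12\eta B^bH(|\lambda_j|)>C_1H(|\lambda_j|).
\]
This contradicts Lemma~\ref{L:Liouville} and proves the claim.

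Thus $k\leq b+2$, and Step 1 gives $\#\mathcal E\leq(b+2)(2B^2+1)^{b+2}$. \qed

\section{Estimation of local intersections}\label{sec:local}

\subsection{Overview}
The goal of this section is the following estimate, which holds for each individual $m$.

\begin{proposition}\label{P:single}
Let $v$ be a place and let $\varepsilon>0$. There are $\eta>0$ and $m_0$ with the following property. If $m\geq m_0$ and $t_v(m)>\varepsilon T(m)$, then there is an $\eta$-extremal vector $\lambda\in\Lambda_v$ with $Q(\lambda)=m$.
\end{proposition}

We sort the vectors of norm $m$ into three classes according to the size of their period. Most vectors have bounded weight. A small proportion have weight $O(\log m)$; we count these by the circle method. The remaining vectors lie in a sparse sublattice of smaller rank, and we count them by convexity.

\subsection{Two counting lemmas}
Both lemmas use classical arguments. The first is Jarn\'ik's \cite{Jar}.

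\begin{lemma}\label{L:sphere}
Let $\Gamma$ be a Euclidean lattice of rank at most $b+1$ whose nonzero vectors have length at least $1$, and let $X\geq1$. The number of vectors of $\Gamma$ of length exactly $X$ is $O(X^{b-1/3})$, with a constant depending only on $b$.
\end{lemma}

\begin{proof}
Let $r=\rk\Gamma$. We may assume that $r\geq2$. In a Minkowski-reduced basis, the coordinates of a vector of length $X$ are $O(X)$. There are $O(X^{r-2})$ choices for the last $r-2$ coordinates. Once these are fixed, the vectors lie on a circle of radius $\rho\leq X$, in a translate of a planar lattice of covolume at least $\sqrt3/2$.

Three distinct points of the circle are not collinear, so three of our points span a triangle of area at least $\sqrt3/4$. If they lie on an arc of length $s$, the area is at most $s^3/(4\rho)$. Hence $s\geq\rho^{1/3}$, and the circle carries $O(1+\rho^{2/3})$ points. The total is $O(X^{r-4/3})$.
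\end{proof}

The second is Weyl's inequality, used with a weight of small mass.

\begin{lemma}\label{L:circle}
Let $\Gamma$ be a lattice of rank $n\geq5$, with a nondegenerate $\bZ$-valued quadratic form $Q$ and a Euclidean norm $|\cdot|$. Let $m\geq1$ be an integer and let $\delta>0$. Let $\varphi:\Gamma\to[0,1]$ be a function of the form $\varphi(\lambda)=\int e(\theta(\lambda))\,d\nu(\theta)$, where $\nu$ is a probability measure on $\Hom(\Gamma,\bR)$. If
\[
\sum_{\lambda\in\Gamma}\varphi(\lambda)e^{-|\lambda|^2/m}\leq\delta\,m^{n/2},
\]
then
\[
\sum_{Q(\lambda)=m}\varphi(\lambda)e^{-|\lambda|^2/m}\ll\delta^{1/10}m^{n/2-1},
\]
with a constant depending only on $(\Gamma,Q,|\cdot|)$.
\end{lemma}

\begin{proof}
Put $X=\sqrt m$, and for $\alpha\in[0,1]$ put
\[
F_\theta(\alpha)=\sum_{\lambda\in\Gamma}e^{-|\lambda|^2/X^2}e\bigl(\alpha Q(\lambda)+\theta(\lambda)\bigr),\qquad F(\alpha)=\int F_\theta(\alpha)\,d\nu(\theta).
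\]
The sum to be estimated equals $\int_0^1F(\alpha)e(-m\alpha)\,d\alpha$. By hypothesis,
\begin{equation}\label{eq:trivial}
|F(\alpha)|\leq\delta X^n .
\end{equation}

Identify $\Gamma$ with $\bZ^n$, and let $G$ be the Gram matrix of the bilinear form $(\,,)$ attached to $Q$. Expanding the square gives
\[
|F_\theta(\alpha)|^2\leq\sum_{h\in\Gamma}e^{-|h|^2/(2X^2)}\Bigl|\sum_{\lambda\in\Gamma}e^{-2|\lambda+h/2|^2/X^2}e\bigl(\alpha(\lambda,h)\bigr)\Bigr|.
\]
Apply Poisson summation to the inner sum, and use that $h\mapsto Gh$ is an injection of $\Gamma$ into $\bZ^n$. For some constant $\kappa>0$ we obtain
\[
|F_\theta(\alpha)|^2\ll X^n\,\Theta^n,\qquad\text{where}\quad\Theta=\sum_{j,k\in\bZ}\exp\bigl(-\kappa j^2/X^2-\kappa X^2(\alpha j-k)^2\bigr).
\]

By Dirichlet's theorem we can write $\alpha=a/q+\beta$ with $\gcd(a,q)=1$, $1\leq q\leq X$ and $|\beta|\leq1/(qX)$. The quantity $\Theta$ is a Gaussian sum over the planar lattice $\{(j/X,\,X(\alpha j-k))\}$, which has covolume $1$. This lattice contains the primitive vector $(q/X,\,Xq\beta)$, of length $\rho\leq\sqrt2$. The lattice lines parallel to this vector are $1/\rho$ apart, and summing along each of them gives $\Theta\ll1/\rho$. Hence, uniformly in $\theta$,
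\begin{equation}\label{eq:weyl}
|F_\theta(\alpha)|\ll X^n\bigl(q(1+X^2|\beta|)\bigr)^{-n/2}.
\end{equation}
The same bound holds for $F$.

Multiply \eqref{eq:trivial} raised to the power $1/10$ by \eqref{eq:weyl} raised to the power $9/10$. Since $9n/20\geq9/4$, we get
\[
\int_0^1|F(\alpha)|\,d\alpha\ll\delta^{1/10}X^n\sum_{q\geq1}q^{1-9/4}\int_\bR\frac{d\beta}{(1+X^2|\beta|)^{9/4}}\ll\delta^{1/10}X^{n-2}.\qedhere
\]
\end{proof}

\subsection{Vectors with moderately small period}

\begin{lemma}\label{L:medium}
Let $0<\delta\leq1$. The following hold for all $m$ larger than a bound depending on $\delta$.
\begin{enumerate}
\item For an embedding $\sigma$,
\[
\#\{\lambda\in\Lambda_\sigma:Q(\lambda)=m,\ \|\per_\sigma(\lambda)\|^2\leq\delta m\}\ll\delta^{1/10}m^{b/2}.
\]
\item For a prime $\fp$, we have $\#\{\lambda\in\Lambda_{\fp,1}:Q(\lambda)=m\}\ll m^{b/2}$. Moreover, there is an integer $n_\delta\geq n_0$, independent of $m$, such that
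\[
\#\{\lambda\in\Lambda_{\fp,n_\delta}:Q(\lambda)=m\}\ll\delta^{1/10}m^{b/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\varphi(\lambda)=\exp(-\|\per_\sigma(\lambda)\|^2/(\delta m))$, which is the Fourier transform of a Gaussian probability measure. As $m\to\infty$, the Riemann sum $m^{-(b+2)/2}\sum_\lambda\varphi(\lambda)e^{-|\lambda|^2/m}$ tends to a fixed multiple of
\[
\int_{\Lambda_\sigma\otimes\bR}\exp\bigl(-|y|^2-\|\per_\sigma(y)\|^2/\delta\bigr)\,dy\ll\delta .
\]
Each vector to be counted has $|\lambda|^2\leq3m$ by \eqref{eq:majorant}, so it satisfies $\varphi(\lambda)e^{-|\lambda|^2/m}\geq e^{-4}$. Now apply Lemma~\ref{L:circle}.

(2) If $\rk\Lambda_{\fp,1}\leq b+1$, then Lemma~\ref{L:sphere} gives $O(m^{b/2-1/6})$ vectors of norm $m$. Both claims follow, with $n_\delta=n_0$.

Suppose that the rank is $b+2$. Lemma~\ref{L:circle} with $\varphi=1$ gives the first claim. Since $\bigcap_n\Lambda_{\fp,n}=0$, some $\Lambda_{\fp,n_\delta}$ with $n_\delta\geq n_0$ is contained in a subgroup $\Gamma'\subset\Lambda_{\fp,1}$ of finite index at least $1/\delta$. The indicator function $\varphi$ of $\Gamma'$ is the average of the characters of $\Lambda_{\fp,1}/\Gamma'$. For large $m$ it satisfies $\sum_\lambda\varphi(\lambda)e^{-|\lambda|^2/m}\ll\delta m^{(b+2)/2}$. Lemma~\ref{L:circle} gives the second claim.
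\end{proof}

\subsection{Vectors with very small period}
Fix a place $v$. Put $C_3=2C_2+b+3$ and
\[
E_m(t)=\{\lambda\in\Lambda_v:Q(\lambda)=m,\ u_v(\lambda)\geq t\}.
\]

\begin{lemma}\label{L:tail}
For all large $m$ and all $t\geq C_3\log m$,
\[
\#E_m(t)\ll\bigl(T(m)/t\bigr)^{1-\frac1{3b}}.
\]
\end{lemma}

\begin{proof}
We may assume that $E_m(t)$ is nonempty. Its elements have length at most $\sqrt{m+2}\leq m$. Let $\Gamma$ be the intersection of $\Lambda_v$ with the $\bQ$-span of $E_m(t)$. By Lemma~\ref{L:span},
\begin{equation}\label{eq:Gamma}
u_v(\mu)\geq t-C_2\log m\geq t/2\qquad\text{for all }\mu\in\Gamma\text{ with }|\mu|\leq m .
\end{equation}

A fixed nonzero vector of $\Lambda_v$ has a nonzero period, so by \eqref{eq:Gamma} it does not lie in $\Gamma$ once $m$ is large. As $\Gamma$ is saturated, this gives $\rk\Gamma\leq b+1$.

Let $\mu_0$ be a shortest nonzero vector of $\Gamma$. Then $|\mu_0|\leq m$, so \eqref{eq:Gamma} and Lemma~\ref{L:Liouville} give $C_1H(|\mu_0|)\geq t/2$. Thus
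\begin{equation}\label{eq:minimum}
|\mu_0|\gg(t/\log m)^{1/b}.
\end{equation}

Next we claim that $Q(y)\geq\frac12|y|^2$ on $\Gamma\otimes\bR$. This is clear at a finite place. At an archimedean place, choose a basis of $\Gamma\otimes\bR$ from $E_m(t)$. By Cramer's rule, a vector $y$ with $|y|=1$ has coordinates $O(m^{b+2})$ in this basis. Hence $\|\per_v(y)\|\ll m^{b+2}e^{-t}\leq1/m$, and the claim follows from \eqref{eq:majorant}.

We can now apply Lemma~\ref{L:sphere} to $\Gamma$ with the norm $\sqrt Q$, rescaled so that its minimum is $1$. By \eqref{eq:minimum}, the set $E_m(t)$ lies on a sphere of radius
\[
1\leq X\ll\sqrt m\,(\log m/t)^{1/b}\ll\bigl(T(m)/t\bigr)^{1/b}.
\]
The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{P:single}}
Let $\delta,\eta\in(0,1)$, and let $m$ be large in terms of $\delta$. Suppose that no vector $\lambda\in\Lambda_v$ with $Q(\lambda)=m$ is $\eta$-extremal. We bound $t_v(m)$.

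Call a vector occurring in \eqref{eq:tsigma} or \eqref{eq:tp} \emph{far} if $\|\per_\sigma(\lambda)\|^2>\delta m$ in the case $v=\sigma$, and if $\lambda\notin\Lambda_{\fp,n_\delta}$ in the case $v=\fp$. Each far vector contributes at most a constant depending on $\delta$. By Lemma~\ref{L:medium} there are $O(m^{b/2})$ vectors in all. So the far vectors contribute at most $C(\delta)m^{b/2}$ for some constant $C(\delta)$.

Every other vector lies in $\Lambda_v$ and contributes at most $2\log m+4u_v(\lambda)$. By Lemma~\ref{L:medium}, those with $u_v(\lambda)<C_3\log m$ contribute $O(\delta^{1/10}T(m))$ in total.

The remaining vectors lie in $E=E_m(C_3\log m)$, and each contributes at most $6u_v(\lambda)$. None of them is $\eta$-extremal. So they all satisfy $u_v(\lambda)\leq\eta H(\sqrt{m+2})\leq C_4\eta T(m)$ for a constant $C_4$. For every $t>0$ we have
\[
\#\{\lambda\in E:u_v(\lambda)\geq t\}\ll\bigl(T(m)/t\bigr)^{1-\frac1{3b}}.
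\]
For $t\geq C_3\log m$ this is Lemma~\ref{L:tail}, and for smaller $t$ it follows from the case $t=C_3\log m$. Therefore
\[
\sum_{\lambda\in E}u_v(\lambda)\ll\int_0^{C_4\eta T(m)}\bigl(T(m)/t\bigr)^{1-\frac1{3b}}\,dt\ll\eta^{\frac1{3b}}\,T(m).
\]

Adding the three contributions, we find
\[
t_v(m)\leq C(\delta)\,m^{b/2}+C_5\bigl(\delta^{1/10}+\eta^{\frac1{3b}}\bigr)T(m),
\]
where $C_5$ is independent of $\delta$, $\eta$ and $m$. Choose $\delta$ and $\eta$ so that the second term is at most $\frac12\varepsilon T(m)$. The first term is at most $\frac12\varepsilon T(m)$ for large $m$. Thus $t_v(m)\leq\varepsilon T(m)$. \qed

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $c_1$ be as in \eqref{eq:lower}, and put $\varepsilon=c_1/(2\,\#S)$. For $v\in S$ let
\[
\Delta_v=\{m\geq1:t_v(m)>\varepsilon T(m)\}.
\]
By Proposition~\ref{P:single} there is an $\eta>0$ such that every large $m\in\Delta_v$ equals $Q(\lambda)$ for some $\eta$-extremal $\lambda\in\Lambda_v$. Such a vector has $u_v(\lambda)>0$, so $\sqrt m\leq|\lambda|\leq\sqrt{m+2}$.

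Let $M$ be large, and put $M_1=\sqrt M$ and $M_2=e^{M_1}$. If $m\in[M,e^M]$, then
\[
|\lambda|\in[M_1,e^{M_1}]\cup[M_2,e^{M_2}].
\]
Distinct $m$ give distinct vectors. Theorem~\ref{T:gap} therefore shows that $\Delta_v$ is tower-sparse, and so is the finite union $\bigcup_{v\in S}\Delta_v$.

For every large $m$ outside this union, \eqref{eq:lower} gives
\begin{equation}\label{eq:final}
\sum_{\fp\notin S}l_\fp(m)\log N\fp=\sum_vt_v(m)-\sum_{v\in S}t_v(m)\geq\tfrac12c_1T(m).
\end{equation}
This proves the theorem with $c=c_1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
(1) Enlarging $S$ only enlarges the set of $S$-integral divisors. So we may assume that $S$ contains the primes inverted in \S\ref{sub:gspin}(b). Choose a nonzero $w\in L^\perp$; then $Q(w)>0$. The integers
\[
m-k^2Q(w),\qquad 0\leq k\leq\sqrt{m/(2Q(w))},
\]
are distinct and lie in $[m/2,m]\subset[m/2,e^{m/2}]$. Their number tends to infinity with $m$.

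For large $m$, Theorem~\ref{T:main} therefore gives an integer $k$, a prime $\fp\notin S$, and a vector $\lambda\in\Lambda_{\fp,1}$ with $Q(\lambda)=m-k^2Q(w)$. By \S\ref{sub:gspin}(b), the sum $\lambda+kw$ is a special endomorphism of norm $m$ of the image of $x$ modulo $\fp$. Hence $\cZ^\sharp(m)$ is not $S$-integral to the image of $x$.

(2) The hypothesis says that for each $v\in S$ and each $\eta>0$ there are only finitely many $\eta$-extremal vectors. By Proposition~\ref{P:single}, each $\Delta_v$ is finite. So \eqref{eq:final} holds for all large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:appl}]
It suffices to prove the last assertion. Indeed, suppose that only finitely many primes occurred for $m\in\Delta$. We could put them all in $S$, and $\Delta$ would then be contained in a tower-sparse set. In proving the last assertion we are free to enlarge $K$ and $S$.

For (1), take $L=\bZ^5$ with $Q=y_0^2+y_1y_2-y_3y_4$, which is maximal. Over $\bZ[1/2]$, the stack $\cM$ is the moduli stack of principally polarized abelian surfaces, and the Kuga--Satake scheme is isogenous to a power of the universal surface. The special endomorphisms are the Rosati-invariant endomorphisms of trace zero. See \cite{KR} and \cite[\S2.1]{Jia} for these facts.

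Since $A$ has potentially good reduction everywhere, it defines a point $x\in\cM(\cO_K)$. Since $\End(A_{\overline K})=\bZ$, the generic fiber of $x$ lies on no special divisor. By Theorem~\ref{T:main}, for every $m$ outside a tower-sparse set there are a prime $\fp\notin S$ and an endomorphism $\lambda$ of $A_{\overline{\mathbb F}_\fp}$ of trace zero with $\lambda^2=m$. Then $\bZ[\lambda]\simeq\bZ[t]/(t^2-m)$.

For (2), let $L$ be the orthogonal complement of $\xi$ in $H^2(Y(\bC),\bZ)$, with $Q(\lambda)=-\frac12\lambda^2$. It has signature $(19,2)$. Its discriminant group is cyclic of order $2d$, with quadratic form $a\mapsto a^2/(4d)$ modulo $\bZ$. As $d$ is squarefree, this form has no nonzero isotropic element, so $L$ is maximal.

The Kuga--Satake construction attaches to $Y$ a point $x\in\cM(\cO_K)$; see \cite[\S9]{SSTT}. Its generic fiber lies on no special divisor, by the Lefschetz theorem on $(1,1)$-classes. At a prime $\fp\nmid2d$ where $(Y,\xi)$ has good reduction, Madapusi Pera \cite{MP15} identifies $(\Lambda_{\fp,1},Q)$ with the orthogonal complement of $\xi$ in $\Pic(Y_{\overline{\mathbb F}_\fp})$, equipped with $-\frac12$ times the self-intersection. The assertion now follows from Theorem~\ref{T:main}.
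\end{proof}

\begin{remark}
The proof isolates what remains of Question~\ref{Q} for the divisors $\cZ(m)$ in our setting. By Theorem~\ref{T:finite}(2), it would suffice to replace the constant $C_1$ in Lemma~\ref{L:Liouville} by any function of $|\lambda|$ tending to zero. We do not know how to do this.
\end{remark}

\begin{thebibliography}{AGHMP}

\bibitem[AGHMP]{AGHMP} F.~Andreatta, E.~Goren, B.~Howard and K.~Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. (2) \textbf{187} (2018), 391--531.

\bibitem[BIR]{BIR} M.~Baker, S.~Ih and R.~Rumely, \emph{A finiteness property of torsion points}, Algebra Number Theory \textbf{2} (2008), 217--248.

\bibitem[Bru]{Bru} J.~H.~Bruinier, \emph{Borcherds products on $O(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. \textbf{1780}, Springer, 2002.

\bibitem[CO]{CO06} C.-L.~Chai and F.~Oort, \emph{Hypersymmetric abelian varieties}, Pure Appl. Math. Q. \textbf{2} (2006), 1--27.

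\bibitem[Cha]{Cha18} F.~Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. \textbf{167} (2018), 2039--2072.

\bibitem[Hab]{Hab} P.~Habegger, \emph{Singular moduli that are algebraic units}, Algebra Number Theory \textbf{9} (2015), 1515--1524.

\bibitem[HMR]{HMR} S.~Herrero, R.~Menares and J.~Rivera-Letelier, \emph{There are at most finitely many singular moduli that are $S$-units}, Compos. Math. \textbf{160} (2024).

\bibitem[HMP]{HMP} B.~Howard and K.~Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque \textbf{421} (2020), 187--297.

\bibitem[Jar]{Jar} V.~Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem[Jia]{Jia} R.~Jiang, \emph{Splitting of almost ordinary abelian surfaces in families and the $S$-integrality conjectures}, arXiv preprint, 2023.

\bibitem[JS]{JS} R.~Jiang and A.~N.~Shankar, \emph{$S$-integrality for families of ordinary K3 surfaces and algebraicity theorems}, arXiv:2609.25703.

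\bibitem[KR]{KR} S.~Kudla and M.~Rapoport, \emph{Cycles on Siegel threefolds and derivatives of Eisenstein series}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{33} (2000), 695--756.

\bibitem[MP15]{MP15} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015), 625--668.

\bibitem[MP16]{MP16} K.~Madapusi Pera, \emph{Integral canonical models for spin Shimura varieties}, Compos. Math. \textbf{152} (2016), 769--824.

\bibitem[MT]{MT} D.~Maulik and S.~Tayou, \emph{Vanishing of Brauer classes on K3 surfaces under reduction}, arXiv:2303.16401.

\bibitem[Mes]{Mes} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. \textbf{264}, Springer, 1972.

\bibitem[SSTT]{SSTT} A.~N.~Shankar, A.~Shankar, Y.~Tang and S.~Tayou, \emph{Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields}, Forum Math. Pi \textbf{10} (2022), e21; arXiv:1909.07473.

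\bibitem[ST]{ST20} A.~N.~Shankar and Y.~Tang, \emph{Exceptional splitting of reductions of abelian surfaces}, Duke Math. J. \textbf{169} (2020), 397--434.

\bibitem[Tay]{Tay} S.~Tayou, \emph{Picard rank jumps for K3 surfaces with bad reduction}, arXiv:2203.09559.

\end{thebibliography}
\end{document}
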